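# The Siegel–Klingen theorem and critical Hecke L-values in characteristic p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of the Siegel–Klingen theorem for the Goss zeta function of an arbitrary totally real extension of global function fields, with a reciprocity law and an integrality theorem of Deligne–Ribet type. More generally, we prove that the value of every critical characteristic-$p$ Hecke $L$-series is an algebraic multiple of an explicit monomial in CM periods. The values are specializations of one unit-equivariant coherent cohomology class, which is determined by its residue and a trace relation.

## 1. Introduction

Let $K$ be a global function field with constant field $\mathbb F_q$ of characteristic $p$. Fix a place $\infty$, and let $A$ be the ring of functions regular away from $\infty$. Let $C$ be the completion of an algebraic closure of $K_\infty$, and let $\bar K\subset C$ be the algebraic closure of $K$.

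Let $L/K$ be finite and separable. Write $R$ for the integral closure of $A$ in $L$, $N$ for the norm to $K$, and $d$ for the number of places of $L$ above $\infty$. The extension is *totally real* if $\infty$ splits completely. Goss's zeta values are
$$\zeta_L(n)=\sum_{0\ne\mathfrak b\subset R}[N\mathfrak b]^{-n}\in C\qquad(n\ge1),$$
where $[\,\cdot\,]$ is Goss's $\bar K^\times$-valued homomorphism on ideals, with $[xA]=x/\operatorname{sgn}(x)$.

Fix a rank one Drinfeld $A$-module with period lattice $\tilde\pi A$, defined over a finite extension $H$ of $K$. For $A=\mathbb F_q[\theta]$ we take the Carlitz module and $H=K$. The Galois group of $H$ acts on the torsion points through a character $\kappa$ with values in $\hat A^\times$.

### Previous results

Carlitz [Ca] proved that $\zeta_K(n)/\tilde\pi^n\in K$ when $A=\mathbb F_q[\theta]$ and $q-1\mid n$. Goss extended this to general $A$ and to *abelian* totally real extensions, by factoring into Dirichlet $L$-series; see [Go1], [Go2, Ch. 8] and [Th, Ch. 5]. For number fields, Siegel and Klingen removed the abelian hypothesis. To our knowledge the corresponding problem for Goss's zeta function has remained open.

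The class formulas of Taelman [Ta], Fang [Fa], Demeslay [De] and Anglès–Ngo Dac–Tavares Ribeiro [ANT1, ANT2] express special values as regulators. They give period formulas when the periods have finite index in the unit lattice, as for $\zeta_L(1)$ with $L$ totally real over $\mathbb F_2(\theta)$. For the $n$-th Carlitz tensor power, however, the unit lattice has rank $n[L:K]$, while the periods have rank at most $d$. Ye [Ye] recently used such regulators to prove transcendence of Artin $L$-values over $\mathbb F_q(\theta)$. The period identities of Pellarin [Pe1] and Ferraro [Fe], surveyed in [Pe2], concern rings with one infinite place, whose unit group is finite.

### New results

For a fractional ideal $\mathfrak a$ of $R$ and a subset $X\subset L/\mathfrak a$, let $\tilde X$ be the set of nonzero elements of $L$ lying over $X$. Let $\Delta$ be a square root of the discriminant of a $K$-basis of $L$.

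**Theorem A.** *Let $L/K$ be totally real and $n\geq1$. Let $\Gamma\subset R^\times$ be a torsion-free subgroup of finite index on which $N^n=1$. For a finite $\Gamma$-stable set $X\subset L/\mathfrak a$, put*
$$\zeta(X,n)=\sum_{y\in\tilde X/\Gamma}N(y)^{-n},\qquad \zeta^*(X,n)=\Delta\,\tilde\pi^{-nd}\,\zeta(X,n).$$
*Then $\zeta^*(X,n)\in H^{\rm sep}$, and $g\,\zeta^*(X,n)=\zeta^*(\kappa(g)X,n)$ for all $g\in\operatorname{Gal}(H^{\rm sep}/H)$.*

**Corollary.** *Let $L/K$ be totally real, and let $n\ge1$ be divisible by $q^{\deg\infty}-1$.*

1. *We have $\zeta_L(n)\in\bar K^\times\tilde\pi^{nd}$. If $A=\mathbb F_q[\theta]$ and $D$ is the discriminant of an $A$-basis of $R$, then $\zeta_L(n)\in K^\times\sqrt D\,\tilde\pi^{nd}$.*
2. *Let $\psi$ be an Artin representation of $L$ over $\bar{\mathbb F}_q$ that is trivial on the decomposition groups at infinity. Then*
$$\prod_{\mathfrak p\text{ unramified}}\det\big(1-\psi(\mathrm{Frob}_{\mathfrak p})[N\mathfrak p]^{-n}\big)^{-1}\in\bar K^\times\tilde\pi^{nd\dim\psi}.$$

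These values are therefore transcendental, since $\tilde\pi$ is [Yu]. The case $A=\mathbb F_q[\theta]$ of part 1 can probably also be reached by specializing the formula of [De], although we have not seen this done.

**Theorem B.** *In Theorem A, let $A=\mathbb F_q[\theta]$ and let $\Pi$ be the Carlitz factorial. Identify ideals of $A$ with their monic generators. Then*
$$\Pi(n-1)^d\,D^{n-1/2}\,(N\mathfrak a)^n\,\tilde\pi^{-nd}\,\zeta(X,n)$$
*is integral above every prime $\wp$ of $A$ such that no element of $X$ is killed by a power of $\wp$. In particular, if $q-1\mid n$, then for every nonzero ideal $\mathfrak c\subset R$,*
$$\big((N\mathfrak c)^n-1\big)\,\Pi(n-1)^d\,D^{n-1/2}\,\tilde\pi^{-nd}\,\zeta_L(n)\in A[1/N\mathfrak c].$$

Now let $L/K$ be any finite separable extension, and put $J=\operatorname{Hom}_K(L,\bar K)$. A *Hecke character* of modulus $\mathfrak f$ and type $(n_\sigma)\in\mathbb Z^J$ is a $\bar K^\times$-valued homomorphism $\chi$ on ideals prime to $\mathfrak f$ such that
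$$\chi(yR)=\prod_{\sigma\in J}\sigma(y)^{n_\sigma}\qquad\text{whenever }y\equiv1 \bmod^{\times}\mathfrak f.$$
No sign condition is imposed on $y$; this plays the role of the classical parity condition. We call $\chi$ *critical* if $\Sigma=\{\sigma:n_\sigma<0\}$ contains exactly one embedding inducing each infinite place.

For the next theorem we take $A=\mathbb F_q[\theta]$. This loses nothing: choose $\theta\in A$ with $K/\mathbb F_q(\theta)$ separable and extend the type by zero. In §6 we construct a $t$-module over $\bar K$ with complex multiplication by $R$ of type $\Sigma$. It has nonzero periods $\Omega_\sigma$ for $\sigma\in\Sigma$, and nonzero quasi-periods $\Omega_\sigma$ for $\sigma\notin\Sigma$.

**Theorem C.** *If $\chi$ is critical, then $L(\chi)=\sum_{j\ge0}\sum_{\deg\mathfrak b=j}\chi(\mathfrak b)$, summed over integral ideals prime to $\mathfrak f$, converges, and*
$$L(\chi)\prod_{\sigma\in J}\Omega_\sigma^{\,n_\sigma}\in\bar K.$$

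This is the analogue of the algebraicity theorems of Damerell, Shimura, Katz and Kings–Sprang [KS].

### Method

Bannai, Bekki, Hagihara, Ohshita, Yamada and Yamamoto [B+], building on [BHYY], study a unit-equivariant coherent cohomology class of degree $d-1$ on a punctured torus. Its derivatives at torsion points are zeta values of a totally real number field. They identify its de Rham version with the polylogarithm by means of its residue.

We carry this idea over to $t$-modules. The class is rigidified by a trace operator, as in [BKL, KS]. To compute its values we restrict it to the compact group $L_\infty/\mathfrak a$. There the residue determines the class up to a locally analytic function, and in characteristic $p$ the sums of such a function over division points tend to zero faster than any exponential.

## 2. A general algebraicity theorem

Put $V=L\otimes_KC=C^J$, with coordinates $z_\sigma$. It contains $L_\infty=L\otimes_KK_\infty$. Let $\Sigma=\{\sigma_1,\dots,\sigma_d\}\subset J$ contain one embedding for each infinite place. Write $z_i=z_{\sigma_i}$ and $z=(z_1,\dots,z_d)$, and let $u$ denote the remaining coordinates. Note that $z$ is injective on $L_\infty$.

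Let $G=\mathbb G_a^{[L:K]}$ carry an action $b\mapsto[b]$ of the ring $R$. Write its coordinates as $(x,w)$, with $x=(x_1,\dots,x_d)$. Assume that there is a surjective $R$-linear map
$$\operatorname{Exp}:V\to G(C),\qquad \operatorname{Exp}(z,u)=\big(e(z),\ \alpha u+F(z)\big),\tag{1}$$
whose kernel is a fractional ideal $\mathfrak a\subset L$. Here $e$ and $F$ are entire additive power series, and the Jacobian $de$ and the matrix $\alpha$ are invertible.

Then Exp identifies $L/\mathfrak a$ with the $R$-torsion of $G(C)$. For $b\ne0$ the map $[b]$ is finite étale, since it is surjective with finite kernel and invertible differential. Let $I=(x_1,\dots,x_d)$, let $G_0\subset G$ be the $R$-stable subgroup defined by $I$, and put $U=G\setminus G_0$.

Fix a monomial
$$f=\omega\prod_{\sigma\in J}z_\sigma^{n_\sigma},\qquad\omega\in C^\times,\qquad n_\sigma<0\iff\sigma\in\Sigma.$$
Put $c(b)=\prod_\sigma\sigma(b)^{n_\sigma}$, so that $f(by)=c(b)f(y)$. Assume that $c=1$ on a torsion-free subgroup $\Gamma\subset R^\times$ of finite index. By the unit theorem, $\Gamma\cong\mathbb Z^{d-1}$.

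Let $C\{z\}$ be the ring of convergent power series. Pullback by (1) is a map $C[x,w]\to C\{z\}[u]$ under which $I$ generates $(z_1,\dots,z_d)$. It is an isomorphism on $I$-adic completions. So $f$ defines a nonzero local cohomology class, its *polar part*,
$$r=\sum_{\nu\in\mathbb N^d}r_\nu(w)\,x^{-\nu-\mathbf 1}\in H^d_I(C[x,w])^\Gamma,$$
where $\mathbf 1=(1,\dots,1)$. Since $de$ is constant, the transformation law for Grothendieck residues gives
$$r_\nu(w)=\det(de)\cdot\Big(\text{coefficient of }z^{-\mathbf 1}\text{ in }e(z)^\nu f\big(z,\alpha^{-1}(w-F(z))\big)\Big).\tag{2}$$

Let $|\cdot|_i$ be the normalized absolute value at the $i$-th infinite place, and put $\|y\|=\prod_i|y|_i$. For a finite $\Gamma$-stable set $X\subset L/\mathfrak a$, define the finite sum
$$Z_T(X)=\sum_{y\in\tilde X/\Gamma,\ \|y\|\le T}f(y).$$

**Theorem 2.1.** *Suppose that the $R$-action on $G$ and the polar part $r$ have coefficients in a subfield $k\subset C$.*

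*(a) The limit $Z(X)=\lim_{T\to\infty}Z_T(X)$ exists.*

*(b) We have $Z(X)\in k^{\rm sep}$, and $gZ(X)=Z(gX)$ for $g\in\operatorname{Gal}(k^{\rm sep}/k)$.*

*(c) Suppose that the action and $r$ have coefficients in a valuation ring $\mathcal O\subset k$. Suppose that $[a]$ is finite étale over $\mathcal O$ and $c(a)\in\mathcal O$, for some nonzero nonunit $a\in R$. If $X\subset U(\mathcal O)$, then $Z(X)\in\mathcal O$.*

## 3. The equivariant class

We work over $k_0=k$, or over $k_0=\mathcal O$ in case (c). Put $P=k_0[x,w]$. Fix a nonzero nonunit $a\in R$, chosen as in (c) when $k_0=\mathcal O$, and write $c=c(a)$. On the completion along $G_0$ we have $[a]^*r=cr$. Hence $c\in k_0$ in both cases.

For a $P$-algebra $B$ with a compatible $\Gamma$-action, let $U_B=\operatorname{Spec}B\setminus V(IB)$. Consider the equivariant coherent cohomology group
$$\mathbb H(B)=H^{d-1}\big(\Gamma,\mathrm R\Gamma(U_B,\mathcal O_{U_B})\big).$$
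It is functorial in $B$.

Choose a basis $\varepsilon_1,\dots,\varepsilon_{d-1}$ of $\Gamma$. For $s\in S_{d-1}$ put $\gamma_{s,j}=\varepsilon_{s(1)}\cdots\varepsilon_{s(j)}$. Evaluation of homogeneous cocycles on the fundamental cycle
$$\mathfrak z=\sum_s\operatorname{sgn}(s)\,(\gamma_{s,0},\dots,\gamma_{s,d-1})$$
identifies $H^{d-1}(\Gamma,B)$ with the coinvariants $B_\Gamma$. We use two facts.

* If $IB=B$, then $U_B=\operatorname{Spec}B$ and $\mathbb H(B)=B_\Gamma$.
* If $x_1,\dots,x_d$ is a regular sequence in $B$, there is a natural exact sequence
$$0\to B_\Gamma\to\mathbb H(B)\xrightarrow{\ \rm res\ }H^d_I(B)^\Gamma\to0.\tag{3}$$

The second follows from the localization triangle, because local cohomology is concentrated in degree $d$ and $H^d(\Gamma,B)=0$.

We have $[a]^{-1}U\subset U$. Restriction to $[a]^{-1}U$, followed by the trace of $[a]$, defines an operator $\operatorname{Tr}$ on $\mathbb H(P)$. It acts on the whole sequence (3) for $B=P$.

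The following power-sum lemma is classical; compare [Go2, §8.8].

**Lemma 3.1.** *Let $W$ be a finite $\mathbb F_p$-vector space, and let $l_1,\dots,l_m:W\to C$ be additive, with $m<\dim W$. Then $\sum_{v\in W}l_1(v)\cdots l_m(v)=0$.*

*Proof.* Expand in coordinates on $W$. Each monomial omits some coordinate, and summing over that coordinate multiplies it by $p$. ∎

**Proposition 3.2.** *There is a unique $\mathcal E\in\mathbb H(P)$ with $\operatorname{res}\mathcal E=r$ and $c\operatorname{Tr}\mathcal E=\mathcal E$.*

*Proof.* The map $[a]$ restricts to a linear automorphism of $G_0$. Since $[a]$ is finite étale, $G_0$ is open and closed in $[a]^{-1}G_0$, and $[a]$ induces an automorphism of the completion along $G_0$. So $\operatorname{Tr}$ acts on $H^d_I(P)$ as the inverse of $[a]^*$. Thus $c\operatorname{Tr}r=r$.

For $h\in P$, the values of $\operatorname{Tr}^jh$ are sums of $h$ over cosets of $G[a^j]\cong\mathfrak a/a^j\mathfrak a$. This space has $\mathbb F_p$-dimension at least $j$. By Lemma 3.1, $\operatorname{Tr}^jh=0$ for $j>\deg h$. Hence $1-c\operatorname{Tr}$ is bijective on $P$, and so on $P_\Gamma$.

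If $\mathcal E_0$ is any lift of $r$ in (3), then $(1-c\operatorname{Tr})\mathcal E_0\in P_\Gamma$. There is therefore exactly one correction of $\mathcal E_0$ by an element of $P_\Gamma$ that is killed by $1-c\operatorname{Tr}$. ∎

Let $X\subset L/\mathfrak a$ be finite and $\Gamma$-stable, with $0\notin X$. Then $X\subset U(C)$, as checked at the start of §4. Suppose that $X\subset U(k')$, where $k'\subset C$ is a $k_0$-subalgebra. Define $\mathcal E(X)\in k'$ as the image of $\mathcal E$ under
$$\mathbb H(P)\to\mathbb H(k'^X)=(k'^X)_\Gamma\xrightarrow{\ \text{sum over }X\ }k'.$$
This is functorial in $k'$, and in particular it is Galois equivariant. Since traces commute with base change, Proposition 3.2 gives
$$\mathcal E(X)=c^j\,\mathcal E(X_j),\qquad X_j=\{y\in L/\mathfrak a:a^jy\in X\}.\tag{4}$$

## 4. The values of the class

Let $\mathbf T=L_\infty/\mathfrak a$. This is a compact group, and Exp embeds it in $G(C)$.

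The origin is the only point of $\mathbf T$ in $G_0$. Indeed, suppose $e(z(y))=0$. By (1), some point $(z(y),u')$ lies in $\ker\operatorname{Exp}=\mathfrak a$. Since $z$ is injective on $L_\infty$, it follows that $y\in\mathfrak a$.

Call a $C$-valued function on an open subset of $\mathbf T$ *locally analytic* if near each point $y_0$ it is a convergent power series in the $z_\sigma(y-y_0)$. Let $B$ and $B^*$ be the rings of locally analytic functions on $\mathbf T$ and on $\mathbf T\setminus\{0\}$. Dividing each by the ideal of functions vanishing near $0$ gives rings of germs $B_0\subset B_0^*$. All four rings are $\Gamma$-equivariant $P$-algebras, and
$$B^*/B=B_0^*/B_0.\tag{5}$$

We have $B_0=C\{z,u\}$, because a convergent series that vanishes near $0$ in $L_\infty$ is zero. In this ring $x_1,\dots,x_d$ is a regular sequence generating $(z_1,\dots,z_d)$. Also $IB^*=B^*$, because $\mathbf T\setminus\{0\}$ is a disjoint union of open sets on each of which some $x_i$ has no zero.

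### Sums over division points

**Lemma 4.1.** *For $h\in B$ and any finite $X\subset L/\mathfrak a$, we have $c^j\sum_{y\in X_j}h(y)\to0$ as $j\to\infty$.*

*Proof.* Let $\mathbf B(\delta)$ be the subgroup of $L_\infty$ where all $|z_\sigma|\le\delta$. By compactness there are $\delta_0,M>0$ such that $\mathbf B(\delta_0)$ injects into $\mathbf T$ and, for every $y_0\in\mathbf T$,
$$h(y_0+v)=\sum_{\mu\in\mathbb N^J}h_\mu(y_0)\prod_\sigma z_\sigma(v)^{\mu_\sigma}\quad(v\in\mathbf B(\delta_0)),\qquad|h_\mu(y_0)|\le M\delta_0^{-|\mu|}.$$

Fix $\delta<\delta_0$, and write $[\mathbf T:\mathbf B(\delta)]=p^{j_0}$. The set $X_j$ is a union of cosets of $\mathbf T[a^j]\cap\mathbf B(\delta)$, which has dimension at least $j-j_0$. On each coset, the terms with $|\mu|<j-j_0$ sum to zero by Lemma 3.1. Hence
$$\Big|\sum_{y\in X_j}h(y)\Big|\le M(\delta/\delta_0)^{j-j_0}.$$
It suffices to choose $\delta$ with $|c|\,\delta<\delta_0$. ∎

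### A signed fundamental domain

For $0\ne y\in L_\infty$, let $\ell(y)$ be the least index $i$ that maximizes $|y|_i$. This function is locally constant. Put
$$\epsilon(y)=\sum_{s\in S_{d-1}}\operatorname{sgn}(s)\,\operatorname{sgn}\big(\ell(\gamma_{s,0}y),\dots,\ell(\gamma_{s,d-1}y)\big).$$
Here the sign of a tuple is zero unless the tuple is a permutation of $(1,\dots,d)$. The degree argument below is modelled on the signed fundamental domains of [DF].

**Lemma 4.2.** *On the set where $\epsilon\ne0$, all $|y|_i$ are nonzero and their ratios are bounded. There is a sign $\eta=\pm1$ such that $\sum_{\gamma\in\Gamma}\epsilon(\gamma y)=\eta$ for all $y\in L^\times$.*

*Proof.* If $\epsilon(y)\ne0$, each index is maximal for one of the finitely many translates $\gamma_{s,j}y$. This gives the first assertion, and shows that the sum is finite. For $d=1$ we have $\epsilon=1$, so assume $d>1$.

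Let $\mathbb R^d_0$ be the hyperplane of vectors with coordinate sum zero. Let $p_i$ and $\lambda(y)$ be the orthogonal projections to $\mathbb R_0^d$ of the $i$-th basis vector and of $(\log|y|_i)_i$. Triangulate $\Gamma\otimes\mathbb R$ by the translates of the simplices of $\mathfrak z$. Define maps $\phi_1,\phi_2:\Gamma\otimes\mathbb R\to\mathbb R^d_0$, affine on each simplex, by
$$\phi_1(\gamma)=p_{\ell(\gamma y)},\qquad\phi_2(\gamma)=\lambda(\gamma y).$$

The origin is an interior point of the simplex with vertices $p_1,\dots,p_d$. So our sum counts the zeros of $\phi_1$ with signs. By the unit theorem, $\phi_2$ is an affine bijection, and its linear part is independent of $y$.

At a vertex $\gamma$, the inner product $\langle\phi_1,\phi_2\rangle$ is the largest coordinate of $\phi_2(\gamma)$. This tends to $+\infty$ as $\gamma$ leaves finite sets. Since $\phi_2$ varies by a bounded amount on each simplex, $\langle\phi_1,\phi_2\rangle>0$ outside a compact set. On a large sphere the straight-line homotopy from $\phi_1$ to $\phi_2$ therefore avoids $0$. The signed count equals $\deg\phi_2=\pm1$. ∎

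By Lemma 4.2, for small $T>0$ the function
$$f_T=\epsilon\cdot\mathbf 1_{\|y\|\le T}\cdot f$$
is supported in a compact open subgroup of $L_\infty$ that injects into $\mathbf T$. We take $f_T$ to be zero wherever $\epsilon=0$, and regard it as an element of $B^*$.

**Proposition 4.3.** *The image of $\mathcal E$ in $\mathbb H(B^*)=(B^*)_\Gamma$ is represented by $f_T+h$ for some $h\in B$.*

*Proof.* The scheme $U_{B_0}$ is covered by the $d$ affine open sets $\{z_i\ne0\}$, each of which is $\Gamma$-stable. The function $f$ is an invariant alternating Čech $(d-1)$-cocycle for this cover. It defines a class $[f]\in\mathbb H(B_0)$ whose residue is the image of $r$. By (3), the image of $\mathcal E$ in $\mathbb H(B_0)$ differs from $[f]$ by an element of $(B_0)_\Gamma$.

We compute the image of $[f]$ in $\mathbb H(B_0^*)=(B_0^*)_\Gamma$. Let $\chi_i\in B_0^*$ be the indicator function of $\{\ell=i\}$, and put $\chi_i^\gamma(y)=\chi_i(\gamma y)$. Then $\sum_i\chi_i^\gamma=1$ and $\chi_i^\gamma/z_i\in B_0^*$. Hence the formula
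$$\phi\longmapsto\Big[(\gamma_0,\dots,\gamma_m)\mapsto\sum_{i_0,\dots,i_m}\chi_{i_0}^{\gamma_0}\cdots\chi_{i_m}^{\gamma_m}\,\phi_{i_0\dots i_m}\Big]$$
defines an equivariant chain map from the Čech complex over $B_0^*$ to $\operatorname{Map}(\Gamma^{\bullet+1},B_0^*)$. Both complexes resolve $B_0^*$, and the map extends the identity. Applying it to $f$ and evaluating on $\mathfrak z$ gives $\epsilon f$, which is the germ of $f_T$.

Let $\Phi\in B^*$ represent the image of $\mathcal E$. We have shown that $\Phi-f_T$ vanishes in $(B_0^*/B_0)_\Gamma$. By (5) and the right exactness of coinvariants, its class in $(B^*)_\Gamma$ comes from $B$. ∎

### Proof of Theorem 2.1

Group terms into $\Gamma$-orbits, apply Lemma 4.2, and multiply $y$ by $a^j$. For small $T$ and any finite $\Gamma$-stable $X$, this gives
$$c^j\sum_{y\in X_j\setminus\{0\}}f_T(y)=\eta\,Z_{T\|a\|^j}(X).\tag{6}$$

The function $f_T-f_{T/q}$ vanishes near $0$, so it lies in $B$. By (6) and Lemma 4.1,
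$$Z_{T\|a\|^j}(X)-Z_{T\|a\|^j/q}(X)\to0.$$
All norms lie in $q^{\mathbb Z}$, and $\|a\|>1$. Letting $T$ run through small representatives of $q^{\mathbb Z}/\|a\|^{\mathbb Z}$, we obtain $Z_{q^i}(X)-Z_{q^{i-1}}(X)\to0$. This proves (a).

Suppose $0\notin X$. By (4), Proposition 4.3 and (6),
$$\mathcal E(X)=\eta\,Z_{T\|a\|^j}(X)+c^j\sum_{y\in X_j}h(y).$$
Letting $j\to\infty$ and using Lemma 4.1, we get
$$Z(X)=\eta\,\mathcal E(X).$$
The torsion points of $G$ are separable over $k$. So the functoriality of $\mathcal E(X)$ proves (c), and proves (b) when $0\notin X$.

Since $Z$ is additive in $X$, only $X=\{0\}$ remains. The character $b\mapsto c(b)$ of $L^\times$ is nontrivial, because $L$ is Zariski dense in $V$. The nonzero nonunits of $R$ generate $L^\times$, so we may choose $a$ with $c\ne1$. The relation $Z(\{0\})=cZ(\mathbf T[a])$ then gives
$$(1-c)\,Z(\{0\})=c\,Z(\mathbf T[a]\setminus\{0\}).$$
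The set on the right is Galois stable, so $Z(\{0\})\in k$. ∎

## 5. Totally real extensions

Here $\Sigma=J$, and there are no variables $u$ or $w$.

**Proof of Theorem A.** Write $\mathfrak a=\bigoplus_{j=1}^d\mathfrak c_jb_j$ with fractional $A$-ideals $\mathfrak c_j\supset A$. Let $(b_j^*)$ be the basis dual to $(b_j)$ under the trace. We may take $\Delta=\det(\sigma_i(b_j))$.

Let $e_j$ be the exponential function of the lattice $\tilde\pi\mathfrak c_j$. It is the exponential of $\tilde\pi A$ followed by the additive polynomial with derivative $1$ whose roots are the $\mathfrak c_j^{-1}$-torsion points. It therefore has coefficients in $H$. Define
$$\operatorname{Exp}(z)=e(z)=\Big(e_j\big(\tilde\pi\textstyle\sum_i\sigma_i(b_j^*)z_i\big)\Big)_{1\le j\le d}.$$
This map is surjective with kernel $\mathfrak a$, and $\det(de)=\tilde\pi^d/\Delta$.

If $\beta\in K$ and $\beta\mathfrak c_i\subset\mathfrak c_j$, then $e_j\circ\beta\circ e_i^{-1}$ is an additive polynomial over $H$. So the action of $R$ on $\mathfrak a$ induces an action on $G=\mathbb G_a^d$ defined over $H$. The Galois group acts on the torsion $L/\mathfrak a$ through $\kappa$.

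Take $f=\Delta\,\tilde\pi^{-nd}(z_1\cdots z_d)^{-n}$. By (2), $r_\nu$ is the coefficient of $(z_1\cdots z_d)^{n-1}$ in
$$\prod_je_j\Big(\sum_i\sigma_i(b_j^*)z_i\Big)^{\nu_j}.\tag{7}$$
This coefficient lies in $H^{\rm sep}$. The Galois group acts on (7) by permuting the $z_i$, so $r_\nu\in H$. Theorem 2.1(b) applies with $k=H$, and $Z(X)=\zeta^*(X,n)$. ∎

**Proof of the Corollary.** Write $R^\times=\mu\times\Gamma$, where $\mu$ is the group of nonzero constants of $L$. Its order is $-1$ modulo $p$. Sorting ideals into classes gives
$$\zeta_L(n)=-\sum_{\mathfrak a}[N\mathfrak a]^n\sum_{y\in(\mathfrak a\setminus0)/\Gamma}N(y)^{-n},\tag{8}$$
where $\mathfrak a$ runs through representatives of the class group. The value $\zeta_L(n)$ is a $1$-unit, hence nonzero. Part 1 follows from Theorem A with $X=\{0\}$.

If $\dim\psi=1$, then $\psi$ is a ray class character of some modulus $\mathfrak f$, with no condition at infinity. Let $\mathfrak b$ be an integral ideal prime to $\mathfrak f$. The integral ideals in its ray class are the $y\mathfrak b$ with $0\ne y\in1+\mathfrak f\mathfrak b^{-1}$, where $y$ is taken modulo the units congruent to $1$ modulo $\mathfrak f$. This unit group is the product of a free group $\Gamma$ and a finite group of order prime to $p$. So Theorem A applies to each ray class, and the Euler product is again nonzero.

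By Brauer's theorem and the surjectivity of the decomposition map [Se, §§10, 16], a general $\psi$ is, in the Grothendieck group, an integral combination of representations induced from characters. These characters belong to subfields of the field cut out by $\psi$, which are totally real over $K$. Unramified Euler factors are compatible with exact sequences and induction, and each lies in $\bar K^\times$. Comparing dimensions gives part 2. ∎

**Proof of Theorem B.** Take all $\mathfrak c_j=A$. Then each $e_j$ is the Carlitz exponential $\sum_iz^{q^i}/\Pi(q^i)$, and the action of $R$ is defined over $A$. Let $\mathcal O$ be a valuation ring of $\bar K$ above $\wp$. Choose a nonconstant $a\in A$ prime to $\wp$. Then $[a]$ is finite étale over $\mathcal O$, and $c(a)=a^{-nd}\in\mathcal O$.

Torsion points are integral, and prime-to-$\wp$ torsion injects under reduction. So a torsion point reducing to zero is killed by a power of $\wp$. Hence $X\subset U(\mathcal O)$.

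Up to $\mathbb F_q^\times$ we have $\Delta=N\mathfrak a\sqrt D$. The number in the theorem is thus, up to $\mathbb F_q^\times$, the value $Z(X)$ for the previous $f$ multiplied by $\Pi(n-1)^d(D\,N\mathfrak a)^{n-1}$. We must show that the new polar part is integral.

The $b_j^*$ form a basis of $(\mathfrak a\mathfrak d)^{-1}$, where $\mathfrak d$ is the different. Choose $\beta\in L$ generating $\mathfrak a\mathfrak d$ at the primes above $\wp$. Then $\sigma_i(\beta b_j^*)\in\mathcal O$, and $N\beta$ equals $D\,N\mathfrak a$ up to a unit of $\mathcal O$. Substitute $\sigma_i(\beta)z_i$ for $z_i$ in (7). Up to a unit, the new $r_\nu$ is $\Pi(n-1)^d$ times the coefficient of $(z_1\cdots z_d)^{n-1}$ in
$$\prod_j\Big(\sum_ie_j\big(\sigma_i(\beta b_j^*)z_i\big)\Big)^{\nu_j}.$$
Since $\Pi(i)\Pi(j)$ divides $\Pi(i+j)$ [Go2, Ch. 9], the series $\sum_m a_m z^m/\prod_i\Pi(m_i)$ with $a_m\in\mathcal O$ form a ring. The product above belongs to this ring. So $r_\nu\in\mathcal O$, and Theorem 2.1(c) applies.

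For the last assertion, take $X=(\mathfrak c^{-1}\mathfrak a/\mathfrak a)\setminus\{0\}$ and $\wp\nmid N\mathfrak c$. By (8), the sum of $(N\mathfrak a)^n\zeta(X,n)$ over the ideal classes is $(1-(N\mathfrak c)^n)\zeta_L(n)$. The normalized value lies in $K$ by the Corollary, and it is integral at every such $\wp$. ∎

## 6. Critical Hecke characters

Let $A=\mathbb F_q[\theta]$, and write $t=\theta\otimes1\in R\otimes_{\mathbb F_q}\bar K$. Let $\tau$ denote the $q$-power Frobenius. We use the following results of Anderson [An, Theorems 1 and 4].

* Let $M$ be a $\bar K[t,\tau]$-module that is free of finite rank over $\bar K[t]$ and finitely generated over $\bar K[\tau]$, with $t-\theta$ nilpotent on $M/\tau M$. Then, functorially, $M=\operatorname{Hom}_{\mathbb F_q}(E,\mathbb G_a)$ for an abelian $t$-module $E$ over $\bar K$, and $M/\tau M$ is dual to $\operatorname{Lie}E$.
* If $M$ has a $\tau$-fixed basis over the Tate algebra $C\langle t\rangle$, then $E$ is uniformizable: $\exp_E$ is surjective, and its kernel $\Lambda$ is free over $A$ of rank $\operatorname{rank}_{\bar K[t]}M$.

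For CM fields, $t$-motives with complex multiplication are constructed in [BCPW]. The shtuka construction below needs no CM hypothesis on $L$.

**Proposition 6.1.** *Let $\Sigma\subset J$ contain one embedding for each infinite place. There is a uniformizable abelian $t$-module $E$ over $\bar K$ with an action of $R$, such that $\operatorname{Lie}E\cong\bigoplus_{\sigma\in\Sigma}\sigma$ and $M$ is invertible over $R\otimes\bar K$.*

*Proof.* Let $Y/\mathbb F_q$ be the smooth projective curve of $L$; it need not be geometrically connected. View $\sigma_i$ as a point of $Y(\bar K)$, and let $\infty_i\in Y(\bar{\mathbb F}_q)$ be its reduction for the valuation of $C$. Regard $\Sigma$ as a divisor, and put $Q=\sum_i\infty_i$. Superscripts denote Frobenius twists.

The divisor $\Sigma-Q$ has degree zero on each geometric component. By Lang's theorem for $\operatorname{Pic}^0_Y$, there are a divisor $W$ and a rational function $h$ on $Y_{\bar K}$ with
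$$\operatorname{div}h=W^{(1)}-W+\Sigma-Q.$$
Scale $h$ on each component so that it has a well-defined nonzero reduction $\bar h$. Put
$$M=H^0\big(\operatorname{Spec}(R\otimes\bar K),\mathcal O_Y(W)\big),\qquad\tau m=h\,m^{(1)}.$$
Then $\tau M=M(-\Sigma)$. So $R$ acts on $M/\tau M$ by $\bigoplus_i\sigma_i$.

*Finite generation.* Put $W_j=W+Q+Q^{(1)}+\dots+Q^{(j-1)}$ and $M_j=H^0(Y_{\bar K},W_j)$. Since $Q$ meets every infinite place, $M=\bigcup_jM_j$. Also $\tau M_j=H^0(W_{j+1}-\Sigma)$. The sheaves attached to $W_j$ and $W_{j+1}-\Sigma$ have sum $\mathcal O_Y(W_{j+1})$ and intersection $\mathcal O_Y(W_j-\Sigma)$. The latter has no $H^1$ for large $j$. Hence $M_{j+1}=M_j+\tau M_j$ for large $j$.

*Uniformizability.* On reduction, $\operatorname{div}\bar h=\bar W^{(1)}-\bar W$. Let $S$ be the sum of the infinite places. Then $\tau$ acts bijectively on each finite-dimensional space $H^0(Y_{\bar{\mathbb F}_q},\bar W+jS)$. By Lang's lemma these spaces have $\tau$-fixed bases. Their union, the reduction of $M$, therefore descends to $\mathbb F_q[t]$ and has a $\tau$-fixed $\bar{\mathbb F}_q[t]$-basis.

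Lift this basis to a vector $\mathbf m$ of integral sections. By Nakayama's lemma it is a basis over the unit ball of $C\langle t\rangle$. We have $\tau\mathbf m=\Theta\mathbf m$, where $\Theta-1$ has Gauss norm less than $1$. Thus $\tau^j\mathbf m=\Theta^{(j-1)}\cdots\Theta\,\mathbf m$ converges to a $\tau$-fixed basis. ∎

### Periods

Choose $\bar K$-rational coordinates $s_1,\dots,s_d$ on $\operatorname{Lie}E$ on which $R$ acts by $\sigma_1,\dots,\sigma_d$. For $m\in\tau M$, let $(m\circ\exp_E)_j$ be the homogeneous part of degree $q^j$, and put
$$F_m=\sum_{j\ge1}\frac{(m\circ\exp_E)_j}{\theta^{q^j}-\theta}.$$
This is an entire additive series over $\bar K$. Directly from the definition,
$$F_{bm}(s)=F_m(bs)\quad(b\in R),\qquad F_{(t-\theta)m'}=m'\circ\exp_E-dm'\quad(m'\in M).\tag{9}$$

Put $H_{\rm dR}=\tau M/(t-\theta)\tau M$. The de Rham theorem of Gekeler and Anderson ([Ge]; see [HJ] for general $t$-modules) states that, for a uniformizable abelian $t$-module, $m\mapsto F_m|_\Lambda$ induces an isomorphism
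$$H_{\rm dR}\otimes_{\bar K} C\cong\operatorname{Hom}_A(\Lambda,C).$$

In our case $H_{\rm dR}$ is free of rank one over $L\otimes_K\bar K$, and $\Lambda$ has rank one over $R$. Fix $0\ne\lambda_0\in\Lambda$ and write $\Lambda=\mathfrak a\lambda_0$. For each $\sigma\in J$, choose $m_\sigma\in\tau M$ whose class spans the $\sigma$-eigenline. Define
$$\Omega_\sigma=F_{m_\sigma}(\lambda_0).$$
By (9), $F_{m_\sigma}(y\lambda_0)=\sigma(y)\Omega_\sigma$ for $y\in\mathfrak a$. So $\Omega_\sigma\ne0$ by the de Rham theorem. Other choices of $m_\sigma$ and $\lambda_0$ multiply it by an element of $\bar K^\times$.

For $\sigma_i\in\Sigma$ we take $m_{\sigma_i}=(\theta-t)m'$ with $dm'=s_i$. Then (9) gives $\Omega_{\sigma_i}=s_i(\lambda_0)$.

### Proof of Theorem C

Let $\rho\in J\setminus\Sigma$ and $b\in R$. We can write $(b-\rho(b))m_\rho=(t-\theta)\delta_{\rho,b}$ with $\delta_{\rho,b}\in\tau M$. By (9),
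$$F_{m_\rho}(bs)=\rho(b)F_{m_\rho}(s)+\delta_{\rho,b}(\exp_Es).\tag{10}$$

Put $G=E\times\mathbb G_a^{J\setminus\Sigma}$. With $s_i=\Omega_{\sigma_i}z_i$, define
$$\operatorname{Exp}\big((z_\sigma)_\sigma\big)=\Big(\exp_Es,\ \big(\Omega_\rho z_\rho-F_{m_\rho}(s)\big)_\rho\Big).$$
This map has the form (1), is surjective, and has kernel $\mathfrak a$. By (10), it carries multiplication by $b$ to the endomorphism
$$[b](x,w)=\big(bx,\ (\rho(b)w_\rho-\delta_{\rho,b}(x))_\rho\big).$$
Since Exp is surjective, these endomorphisms define an action of $R$ over $\bar K$.

Take $f=\prod_\sigma(\Omega_\sigma z_\sigma)^{n_\sigma}$. In the variables $\Omega_\sigma z_\sigma$, both $f$ and Exp have coefficients in $\bar K$. By (2), so does the polar part $r$.

Write the group of units congruent to $1$ modulo $\mathfrak f$ as $\mu\times\Gamma$, with $\Gamma$ free and $\mu$ finite of order prime to $p$. The existence of $\chi$ implies that $f$ is $\Gamma$-invariant. So Theorem 2.1 applies with $k=\bar K$.

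Choose $\beta\in L^\times$ with $\mathfrak a\subset\beta\mathfrak f$. For an integral ideal $\mathfrak b$ prime to $\mathfrak f$, the set
$$X_{\mathfrak b}=\beta(1+\mathfrak f\mathfrak b^{-1})/\mathfrak a$$
is finite and $\Gamma$-stable. We have $\deg(y\mathfrak b)=\log_q\|y\|+\deg\mathfrak b$. Hence the part of $L(\chi)$ over the ray class of $\mathfrak b$, summed by degree, converges by Theorem 2.1(a) to
$$\frac{\chi(\mathfrak b)}{|\mu|\,c(\beta)}\;Z(X_{\mathfrak b})\prod_\sigma\Omega_\sigma^{-n_\sigma}.$$
By Theorem 2.1(b), $Z(X_{\mathfrak b})\in\bar K$. Summing over the finitely many ray classes proves the theorem. ∎
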